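# Closed subgroups of compactly presented totally disconnected groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which totally disconnected locally compact (tdlc) groups are closed subgroups of compactly generated groups. Apart from σ-compactness, the only obstruction comes from the composition factors of compact open subgroups. The same groups embed in compactly presented tdlc groups, so Higman's embedding theorem holds in this category with no computability hypothesis. We prove the corresponding theorem for simple groups. In particular, every countable group and every second countable $p$-adic Lie group is a closed subgroup of a compactly presented simple tdlc group. We answer questions of Caprace–Cornulier and de la Salle–Tessera.

## 1. Introduction

An *embedding* is a topological isomorphism onto a closed subgroup. A locally compact group is *compactly presented* if it has a presentation with a compact generating set and relators of bounded length.

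Every countable group embeds in a finitely generated group [HNN], which can be taken simple [Sch]. Finite presentation is much more restrictive. A finitely generated group embeds in a finitely presented group if and only if it is recursively presented [Hi]. To embed in a finitely presented simple group, it must have solvable word problem.

### Previous results

Caprace and Cornulier [CC] asked which σ-compact locally compact groups embed in compactly generated ones. They showed that abelian groups and compact-by-countable groups do, and they constructed a second countable metabelian tdlc group that does not. They left the question open for real and $p$-adic Lie groups.

Their obstruction comes from Abels' action on a graph of bounded degree, and was developed by Caprace, Reid and Willis [CRW]. Call a profinite group *$d$-bounded* if all composition factors of its finite continuous quotients have order at most $d$. Say that a tdlc group has **finite local type** if it has a $d$-bounded compact open subgroup for some $d$. The obstruction is that a compactly generated tdlc group has finite local type modulo a compact normal subgroup.

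Smith [Sm] constructed compactly generated simple tdlc groups from suitable permutation groups, and Bonn and Giersbach [BG] studied their finiteness properties. De la Salle and Tessera [ST] constructed a continuum of large-scale simply connected vertex-transitive graphs, and asked whether such graphs form uncountably many quasi-isometry classes. I know of no earlier converse to the obstruction above, and of no earlier tdlc version of Higman's theorem.

### New results

**Theorem A.** *For a tdlc group $H$, the following are equivalent.*

1. *$H$ embeds in a compactly generated locally compact group.*
2. *$H$ embeds in a compactly presented tdlc group.*
3. *$H$ acts continuously and properly on a connected graph of bounded degree.*
4. *$H$ is σ-compact, and $H/K$ has finite local type for some compact normal subgroup $K$.*

**Theorem B.** *For a tdlc group $H$, the following are equivalent.*

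1. *$H$ embeds in a compactly generated, topologically simple tdlc group.*
2. *$H$ embeds in a compactly presented, abstractly simple, non-discrete tdlc group.*
3. *$H$ is second countable and has finite local type.*

In both theorems, the new content is that the last condition implies the first two.

**Corollary C.**

- (a) *Every compactly generated tdlc group embeds in a compactly presented tdlc group.*
- (b) *Every countable discrete group, and every second countable group with an open pro-$p$ subgroup, embeds in a compactly presented simple tdlc group. This includes all second countable $p$-adic Lie groups.*
- (c) *The automorphism group of any connected graph of bounded degree embeds in that of a connected, locally finite, vertex-transitive graph.*
- (d) *Compactly presented simple tdlc groups form uncountably many quasi-isometry classes. Hence so do large-scale simply connected, locally finite, vertex-transitive graphs.*

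Part (c) answers both questions in [CC, Remark 2.3]. Part (d) answers the question in [ST, §1.2]; its analogue for compactly generated simple groups was proved in [QI]. Part (b) and the next result answer all parts of [CC, Question 1.6].

**Proposition D.** *There is a second countable real Lie group that embeds in no compactly generated locally compact group. For every prime $p$, there is a second countable $p$-adic Lie group that embeds in no compactly generated $p$-adic Lie group.*

The proof of Theorem A has three parts. Section 3 shows that the relations of any compact-by-(finitely generated) group follow from a compact set of relations in a larger group. Sections 4 and 5 embed $H$ in a group acting on a simply connected complex with finitely many orbits of cells and compact-by-countable stabilisers. Section 6 makes these stabilisers compactly generated.

## 2. Standard facts and the easy implications

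We use the following facts freely; see [CH].

- An embedding is the same as an injective proper continuous homomorphism. If a composite $H\to G'\to G$ of continuous homomorphisms is an embedding, so is $H\to G'$.
- Let $O$ be a subgroup of an abstract group $G$, with a tdlc topology on $O$. Suppose each member of a generating set of $G$ conjugates an open subgroup of $O$ homeomorphically onto an open subgroup of $O$. Then $G$ has a unique group topology in which $O$ is an open subgroup. In particular, amalgams and HNN extensions of tdlc groups along open subgroups are tdlc.
- Compact presentation is preserved by finite direct products, and by amalgams and HNN extensions along compactly generated open subgroups. It passes to quotients by finitely normally generated discrete normal subgroups. If $K$ is compact and normal in $G$, then $G$ is compactly presented if and only if $G/K$ is.
- A compactly generated tdlc group acts properly and vertex-transitively on a connected locally finite graph, called a *Cayley–Abels graph*. This graph is large-scale simply connected if and only if the group is compactly presented.
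- A σ-compact locally compact group is second countable modulo a compact normal subgroup (Kakutani–Kodaira). A connected-by-compact locally compact group has a largest compact normal subgroup, and the quotient is a Lie group.

The class of $d$-bounded groups is closed under closed subgroups, quotients and extensions. Suppose a profinite group acts continuously and faithfully on a connected graph of degree at most $\delta$, fixing a vertex. Then it is $\delta!$-bounded, because the successive quotients of the pointwise stabilisers of balls embed in products of copies of $\mathrm{Sym}(\delta)$.

This proves (3)⇒(4) in Theorem A. It also proves (1)⇒(3) in Theorem B, since a compactly generated, topologically simple tdlc group is finite or acts faithfully on its Cayley–Abels graph. The implications (2)⇒(1) in both theorems, and (2)⇒(3) in Theorem A, are clear.

For (1)⇒(4) in Theorem A, let $H$ be closed in a compactly generated group $G$. Let $G_1$ be the kernel of the action of $G$ on a Cayley–Abels graph of $G/G^\circ$. It is connected-by-compact. Let $K_1$ be its largest compact normal subgroup and put $K=H\cap K_1$, which is normal in $H$. Choose a compact open subgroup $U\ge K$ of $H$ that fixes a vertex. Then $U/(U\cap G_1)$ is $d$-bounded for some $d$. The group $(U\cap G_1)/K$ is a profinite subgroup of a Lie group, hence finite. So $H/K$ has finite local type.

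## 3. Compact-by-discrete groups

Call a tdlc group $N$ **good** if, for some profinite group $C$, the product $N\times C$ is isomorphic to an *open* subgroup of a compactly presented tdlc group.

**Proposition 3.1.** *Every compactly generated tdlc group with a compact open normal subgroup is good.*

Subgroups of good discrete groups are good. Finitely generated recursively presented groups are good by Higman's theorem. The free product of two good discrete groups is good: if $\Gamma_i\times C_i$ is open in $P_i$, then $(\Gamma_1*\Gamma_2)\times C_1\times C_2$ is open in $(P_1\times C_2)*_{C_1\times C_2}(C_1\times P_2)$.

The next lemma combines Higman's rope trick [Hi] with the Kaloujnine–Krasner construction used in [CC].

**Lemma 3.2.** *Let $L$ be a good finitely generated discrete group, and let $\rho:L\to\Gamma$ be an epimorphism onto a discrete group, with finitely normally generated kernel. Let $N$ be a tdlc group and $q:N\to\Gamma$ a continuous epimorphism with compact kernel $W$. Then $N$ is good.*

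*Proof.* **Step 1: a compact extension.** Let $O=L\times C$ be open in a compactly presented tdlc group $P$. Extend $\rho$ to $O$ trivially on $C$. Put
$$N^\infty=\{(n_0,n_1,\dots)\in N^{\mathbb N}: q(n_0)=q(n_1)=\cdots\},$$
and write $q$ also for the map $N^\infty\to\Gamma$, whose fibres are compact.

Choose representatives $s_x$ of the cosets $x\in P/O$, with $s_o=1$ for the trivial coset $o$. Put $c(g,x)=s_{gx}^{-1}gs_x\in O$. Define
$$P^*=\{(g,\eta)\in P\times (N^\infty)^{P/O}: q(\eta_x)=\rho(c(g,x))\text{ for all }x\},$$
with the product topology and the multiplication
$$(g,\eta)(g',\eta')=(gg',(\eta_{g'x}\eta'_x)_x).$$
This is a topological group. For fixed $x$, the function $\rho(c(\cdot,x))$ is locally constant, so the surjection $P^*\to P$ is proper. Hence $P^*$ is tdlc and compactly presented.

Let $O^*$ be the preimage of $O$, and regard $\rho$ as defined on $O^*$. For $a=(g,\eta)\in O^*$, write $\eta_o=(n_0,n_1,\dots)$. Put $\nu(a)=n_0$, and let $\sigma(a)$ be obtained from $a$ by replacing $\eta_o$ with $(n_1,n_2,\dots)$. Since $O$ fixes $o$, both maps are homomorphisms. Together they give a topological isomorphism
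$$(\sigma,\nu):O^*\to\{(a,n)\in O^*\times N:\rho(a)=q(n)\}.$$

**Step 2: an HNN extension.** The group $Q=P^*\times W^{\mathbb N}$ is compactly presented. Consider the following open subgroups of $Q\times N$:
$$O_1=O^*\times W^{\mathbb N}\times W,\qquad O_2=\{(a,w,n)\in O^*\times W^{\mathbb N}\times N:\rho(a)=q(n)\}.$$
There is a topological isomorphism $\theta:O_1\to O_2$ given by
$$\theta(a,w,w')=(\sigma(a),(w',w),\nu(a)).$$
Let $\Pi$ be the HNN extension of $Q\times N$ along $\theta$. It contains $Q\times N$ as an open subgroup, so it suffices to show that $\Pi$ is compactly presented.

**Step 3: the presentation.** Choose a finitely generated free group $F$ mapping onto $L$, and lift this map to $\lambda:F\to O^*$. Let $F$ act on $W$ by conjugation through $\nu\lambda$. The group $\tilde N=W\rtimes F$ is compactly presented. Put $R=\ker(F\to\Gamma)$. Then $N$ is the quotient of $\tilde N$ by the relations
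$$f=\nu\lambda(f)\qquad(f\in R),\tag{3.1}$$
whose right sides lie in $W$.

Let $U$ be the compact kernel of $O_1\to L$. Both $U$ and $\theta(U)$ lie in $Q\times W$. Let $\Pi'$ be generated by $Q\times\tilde N$ and a letter $t$, subject to:

- (i) the relations (3.1) for a finite set of $f$ whose images normally generate $\ker\rho$ in $L$;
- (ii) $tut^{-1}=\theta(u)$ for $u\in U$;
- (iii) $t(\lambda(f),1,1)t^{-1}=(\sigma\lambda(f),1,f)$ for $f$ in a basis of $F$.

Relation (iii) then holds for all $f\in F$. If $f$ is trivial in $L$, then $(\lambda(f),1,1)\in U$, and comparing (ii) with (iii) gives (3.1) for $f$. The elements $f\in R$ for which (3.1) holds in $\Pi'$ form a normal subgroup of $F$. By (i), this subgroup is all of $R$.

We may therefore replace $\tilde N$ by $N$ in the presentation. Relations (ii) and (iii) now say that $t$ induces $\theta$ on a generating set of $O_1$. Thus $\Pi'=\Pi$. The presentation defining $\Pi'$ shows that $\Pi$ is compactly presented. ∎

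To pass beyond recursively presented groups, we store an arbitrary set of integers in a central extension, in the manner of P. Hall [Ha]. Central extensions are also the source of the examples in [ST].

*Proof of Proposition 3.1.* By Lemma 3.2 with $L=\Gamma$, it suffices to treat a finitely generated discrete group $\Gamma=F/R$, where $F$ is free of finite rank. Enumerate $F$ recursively as $w_1,w_2,\dots$. Put $\epsilon_i=0$ if $w_i\in R$, and $\epsilon_i=1$ otherwise.

On $B=\bigoplus_{j\in\mathbb Z}\mathbb F_2v_j$, define a bilinear form by $\beta(v_i,v_j)=\epsilon_{j-i}$ for $j>i$, and $0$ otherwise. Give $B\times\mathbb F_2$ the multiplication
$$(v,s)(v',s')=(v+v',s+s'+\beta(v,v')).$$
Let $\Delta=(B\times\mathbb F_2)\rtimes\langle b\rangle$, where $b$ shifts the basis, and put $a=(v_0,0)$. The word $z_i=[a,b^iab^{-i}]$ is trivial in $\Delta$ exactly when $w_i\in R$. The group $\Delta$ is a central extension of the recursively presented group $(\mathbb Z/2)\wr\mathbb Z$ with kernel $\mathbb Z/2$. So it is good by Lemma 3.2.

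Put $y_i=[z_i,c]$ and $d_i=e^ide^{-i}$, and define
$$\Theta=\langle F,a,b,c,d,e\mid d_iy_id_i^{-1}=w_iy_i\ \ (i\ge1)\rangle .$$
This group is recursively presented, so $\Theta*\Delta$ is good. Let $\Gamma'$ be the quotient of $\Theta*\Delta$ that identifies the two copies of $a$ and the two copies of $b$. It is good by Lemma 3.2.

If $w_i\in R$, then $y_i=1$ in $\Gamma'$, and hence $w_i=1$ in $\Gamma'$. This gives a homomorphism $\Gamma\to\Gamma'$. It remains to show that it is injective.

In $\Gamma*\Delta*\langle c\rangle$, the elements $y_i$ and $w_iy_i$ are either both trivial or both of infinite order. Adjoin stable letters $d_i$ $(i\ge1)$ conjugating $y_i$ to $w_iy_i$, and a free letter $d_0=d$. These letters freely generate a free group, so we may adjoin a stable letter $e$ with $ed_ie^{-1}=d_{i+1}$ for all $i\ge0$. The resulting group contains $\Gamma$, and the inclusion of $\Gamma$ factors through $\Gamma'$. ∎

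## 4. Free products of profinite groups

A **marked group** is an abstract free product $E=F*(\mathop{\ast}_jE_j)$, where $F$ is free and each $E_j$ is an infinite profinite group. Its *pieces* are the conjugates of the $E_j$. Give $E$ the topology whose basic open subgroups are the finite-index subgroups meeting each piece in an open subgroup.

A homomorphism from $E$ to a finite group is continuous if and only if it is continuous on each $E_j$. The topology is Hausdorff, because free products of finite and cyclic groups are residually finite. The completion of $E$ is profinite.

Fix an uncountable cardinal $\kappa$ and a finite group $Q$. We consider pairs $(C,f)$ consisting of a topological group and a continuous homomorphism $f:C\to Q$. Isomorphisms of pairs are topological isomorphisms commuting with the maps to $Q$.

Let $\mathcal F$ be a set of isomorphism types of pairs with $C$ profinite, invariant under inner automorphisms of $Q$. Call $(E,\chi)$ **$\mathcal F$-saturated** if:

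- $E$ is a marked group of cardinality $\kappa$, its free part $F$ has rank $\kappa$, and $\chi:E\to Q$ is onto;
- the restriction of $\chi$ to each piece has type in $\mathcal F$;
- each type in $\mathcal F$ occurs on $\kappa$ pairwise non-conjugate pieces.

**Lemma 4.1.** *Any two $\mathcal F$-saturated pairs are isomorphic.*

*Proof.* Finitely many of the $E_j$ and finitely many basis elements of $F$ generate a subgroup $E'$ with $\chi(E')=Q$. Multiply the other basis elements by suitable elements of $E'$. This gives a new free decomposition in which each element of $Q$ is the image of exactly $\kappa$ basis elements.

Now $\chi(F)=Q$. Replacing each $E_j$ by a conjugate under an element of $F$ again gives a free decomposition. Each $Q$-orbit in $\mathcal F$ accounts for exactly $\kappa$ indices $j$. We can therefore choose the conjugates so that each type accounts for exactly $\kappa$ indices.

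These changes do not alter the pieces or the topology. Make them in both groups, and then match basis elements and factors. ∎

### Construction 4.2

Let $G$ be a non-discrete tdlc group, let $\mathcal T$ be its set of compact open subgroups, and put $\kappa=2^{|G|}$. Let $(C_i)_{i\in I}$ consist of $\kappa$ copies of each member of $\mathcal T\cup\{\mathbb Z\}$. Put
$$D=G*(\mathop{\ast}_{i\in I}C_i).$$
Choose a retraction $\pi:D\to G$ that is continuous on each profinite $C_i$ and trivial on each cyclic $C_i$. For an open subgroup $V\le G$, write $D_V=\pi^{-1}(V)$.

The *pieces* of $D$ are the conjugates of $G$ and of the profinite $C_i$. The pieces of a subgroup are its nontrivial intersections with these. By the Kurosh theorem, every subgroup is the free product of a free group and of suitable representatives of its conjugacy classes of pieces. Its nontrivial intersections with $G$ and with the $C_i$ themselves can all be taken as free factors simultaneously.

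If a subgroup contains $\kappa$ of the cyclic $C_i$, then its free part has rank $\kappa$. To see this, retract $D$ onto the free product of the cyclic $C_i$, killing all pieces.

For $V\in\mathcal T$, the group $D_V$ meets each piece of $D$ in a compact open subgroup. Consider the finite-index subgroups of the groups $D_V$ $(V\in\mathcal T)$ that meet every piece in an open subgroup. This family is closed under conjugation and finite intersections, so it defines a group topology on $D$. With this topology, every open subgroup of such a $D_V$ is a marked group.

The completion $\hat D$ is therefore a tdlc group. The retraction extends to a continuous retraction $\hat\pi:\hat D\to G$, and $\hat\pi^{-1}(V)=\overline{D_V}$ is compact for $V\in\mathcal T$. Thus **$G$ embeds in $\hat D$, and $\hat\pi$ has compact kernel.**

## 5. An action with finitely many orbits of cells

**Proposition 5.1.** *Let $H$ be a tdlc group and $K$ a compact normal subgroup such that $H/K$ is second countable and has finite local type. Then $H$ embeds in a non-discrete σ-compact tdlc group $G$ acting on a simply connected $2$-complex, with the following properties.*

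- (a) *$G$ is transitive on vertices, has finitely many orbits of cells, and preserves an orientation of the edges.*
- (b) *The stabiliser $N$ of a base vertex $y$ is open and has a compact open normal subgroup $W$.*
- (c) *If $e$ is an edge from $y$ to $ty$, then $tWt^{-1}\le W\le G_e$.*
- (d) *$H\cap\bigcap_{g\in G}gWg^{-1}\le K$.*

Multiplying $H$ by the $2$-adic integers, we may assume that it is non-discrete. Fix $d$ such that $H/K$ has a $d$-bounded compact open subgroup.

### Step 1: a complex of subgroups

For any tdlc group $G$, define a $2$-complex $X(G)$ as follows. Its vertices are the compact open subgroups. There is an edge $V\to V'$ when $V'\lhd V$ and $V/V'$ is simple. Any two distinct edges $V\to V_1$ and $V\to V_2$ span a square with fourth vertex $V_1\cap V_2$. The group $G$ acts by conjugation.

Let $X\subset X(H)$ be the full subcomplex on those $V\ge K$ for which $V/K$ is $d$-bounded. It is countable and $H$-invariant. We show that it is simply connected.

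Any two vertices $V_1,V_2$ have a common subnormal open subgroup containing $K$. Indeed, choose open subgroups $N_i\lhd V_i$ with $K\le N_i\le V_1\cap V_2$. Then $N_1\cap N_2$ is normal in both $N_i$. It follows that any finite set of vertices has directed paths to a common vertex. In particular, $X$ is connected.

Any two directed paths from $V$ to $V'$ are homotopic, by the Jordan–Hölder induction on $[V:V']$. If their first edges agree, apply the inductive hypothesis. Otherwise they go first to distinct vertices $V_1,V_2$, and $V'$ is subnormal in $V_1\cap V_2$. By induction we can route both paths through $V_1\cap V_2$, after which they differ by one square.

Given an edge loop, join all its vertices by directed paths to a common vertex. Each resulting triangle is null-homotopic, and hence so is the loop.

The complex $X$ may have infinitely many isomorphism types of cells. We now replace its edges by paths that use only finitely many types.

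### Step 2: standard cells

Apply Construction 4.2 to $H$, with $\pi$ **trivial** on every $C_i$. For $V\in\mathcal T$, we have
$$D_V=V*\Big(\mathop{\ast}_{h\in T,\ i\in I}hC_ih^{-1}\Big),\tag{5.1}$$
where $T$ is a transversal for $V\backslash H$. We regard open subgroups of $D_V$ as vertices of $X(\hat D)$ by taking closures.

Let $\phi:V\to Q$ be a continuous homomorphism to a finite group. A **companion** of $\phi$ is a continuous homomorphism $\psi:D_V\to Q$ with $\psi|_V=\phi$ and the following property.

> For every $h\in H$, every $C\in\mathcal T\cup\{\mathbb Z\}$ and every continuous homomorphism $f:C\to Q$, there are $\kappa$ copies $C_i$ of $C$ such that $\psi(hxh^{-1})=f(x)$ for all $x\in C_i$.

It suffices to check this for $h\in T$, so companions exist by (5.1). The notion is preserved by conjugation by $H$, and by restriction to $D_{V'}$ for an open subgroup $V'\le V$. The components of a companion of $(\phi_1,\phi_2)$ are companions of $\phi_1$ and $\phi_2$. We also need the following fact.

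**(5.2)** If $\psi,\psi'$ are companions of $\phi$, there is $\psi''$ such that $(\psi,\psi'')$ and $(\psi',\psi'')$ are companions of $(\phi,\phi)$.

To prove it, fix $h\in T$ and $C$. Consider the sets of indices on which $\psi$ realises a given $f$, and the corresponding sets for $\psi'$. These are at most $\kappa$ sets of size $\kappa$, so they have pairwise disjoint subsets of size $\kappa$. Using (5.1), define $\psi''$ so that on each of these subsets it realises every continuous homomorphism $C\to Q$ exactly $\kappa$ times.

Now let $(\phi_1,\dots,\phi_r):V\to S_1\times\dots\times S_r$ be a continuous epimorphism, where the $S_a$ are simple of order at most $d$. Let $(\psi_1,\dots,\psi_s)$ be a companion of $(\phi_{a(1)},\dots,\phi_{a(s)})$, with repetitions allowed. Extend each $\phi_a$ to $D_V$ through $\pi$. For a subset $J$ of these $r+s$ homomorphisms, let $E_J\le D_V$ be the intersection of their kernels.

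**Lemma 5.2.** *Let $\chi$ be a tuple, possibly empty, of distinct homomorphisms from this list that lie outside $J$. Suppose that whenever $\phi_a$ occurs in $\chi$, some $\psi_b$ with $a(b)=a$ belongs to $J$. Then the isomorphism type of $(E_J,\chi|_{E_J})$ depends only on the targets of the entries of $\chi$ and on which entries are $\psi$'s. In particular, it does not depend on $V$ or $J$.*

*Proof.* Let $Q$ be the product of the targets of the entries of $\chi$, and let $Q_0$ be the subproduct belonging to the $\psi$'s. Let $\mathcal F$ consist of the types $(C,f)$ with $C\in\mathcal T$ and $f(C)\le Q_0$. By Lemma 4.1, it suffices to show that $(E_J,\chi)$ is $\mathcal F$-saturated.

The $r+s$ homomorphisms are jointly surjective. Indeed, on $\mathop{\ast}_iC_i$ the $\phi$'s vanish and the $\psi$'s are jointly surjective, while the $\phi$'s are jointly surjective on $V$. Hence $\chi(E_J)=Q$.

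Every piece of $E_J$ is open in a $D$-conjugate of some $C_i$ or in a $D_V$-conjugate of $V$. The map $\phi_a$ vanishes on conjugates of $C_i$. On $D_V$-conjugates of $V$, it has the same kernel as any $\psi_b$ with $a(b)=a$. The hypothesis therefore implies that $\chi$ maps every piece of $E_J$ into $Q_0$.

Conversely, let $C\in\mathcal T\cup\{\mathbb Z\}$ and let $f:C\to Q_0$ be a continuous homomorphism. There are $\kappa$ copies $C_i$ of $C$ on which all $\psi$'s in $J$ vanish and $\chi$ restricts to $f$. They lie in $E_J$ and are pairwise non-conjugate. This supplies the required pieces and, for $C=\mathbb Z$, the required free rank. ∎

When $\chi$ has length $0$, $1$ or $2$, the pair $(J,\chi)$ determines a vertex, an edge or a square of $X(\hat D)$, with largest vertex $E_J$. Call these cells **standard**. Say that two cells are *isomorphic* if a topological isomorphism of their largest vertices matches their other vertices.

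By Lemma 5.2, all standard vertices are isomorphic, and there are only finitely many isomorphism types of standard cells. The standard cells form an $H$-invariant subcomplex $Y_0$ of $X(\hat D)$.

### Step 3: mapping $X$ to $Y_0$

Let $e:V\to V'$ be an edge of $X$. Let $\phi:V\to V/V'$ be the quotient map and $\psi$ a companion of $\phi$. There is a path of standard edges
$$p(e,\psi):\qquad D_V=E_\emptyset\ >\ E_{\{\psi\}}\ >\ E_{\{\psi,\phi\}}\ <\ E_{\{\phi\}}=D_{V'}.$$

*Its homotopy class in $Y_0$, relative to its endpoints, is independent of $\psi$.* By (5.2), it suffices to compare $\psi$ and $\psi'$ when $(\psi,\psi')$ is a companion of $(\phi,\phi)$. The groups $E_J$, for $J\subset\{\phi,\psi,\psi'\}$, form a cube. The four faces not containing the edge $E_\emptyset\to E_{\{\phi\}}$ are given by
$$(\emptyset,(\psi,\psi')),\quad(\{\psi\},(\psi',\phi)),\quad(\{\psi'\},(\psi,\phi)),\quad(\{\phi\},(\psi,\psi')).$$
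They are standard, and they form a disc bounded by the two paths.

*The paths around a square of $X$ form a null-homotopic loop in $Y_0$.* The square comes from an epimorphism $(\phi_1,\phi_2):V\to S_1\times S_2$. Choose a companion $(\psi_1,\psi_2)$. For $a=1,2$, let $J_a$ run through
$$\emptyset,\quad\{\psi_a\},\quad\{\psi_a,\phi_a\},\quad\{\phi_a\}.$$
The groups $E_{J_1\cup J_2}$ form a grid of nine squares. Each square is standard, since $\phi_a$ is added only when $\psi_a$ is present. The four sides of the grid are paths $p(e,\psi)$ for the four edges of the original square, formed using restrictions of $\psi_1$ and $\psi_2$.

Choose one path $p_e=p(e,\psi)$ for each edge $e$. We obtain a continuous map $f:X\to Y_0$ with $f(V)=D_V$ and $f(e)=p_e$. Moreover,
$$h\,p_e\simeq p_{he}\qquad(h\in H).\tag{5.3}$$
Since $H$ is σ-compact and has open stabilisers on $Y_0$, there are only countably many paths $hp_e$. So there is a countable connected subcomplex $Y_1\subset Y_0$ that contains $f(X)$ and in which all the homotopies (5.3) can be performed.

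### Step 4: the group

For each pair of isomorphic cells of $Y_1$, adjoin to $\hat D$ a stable letter that induces an isomorphism between them. This HNN extension along countably many compact open subgroups is a σ-compact tdlc group $G_1$.

Put $Y=G_1Y_1\subset X(G_1)$. This complex is countable, with one orbit of vertices and finitely many orbits of cells. Fix a vertex $U$ of $X$ and put $W=\overline{D_U}$. The group $G_1$ is generated by $W$, $H$ and the stable letters. Each of these generators $g$ satisfies $gY_1\cap Y_1\ne\emptyset$, so $Y$ is connected.

Let $\tilde Y$ be the universal cover of $Y$. Since $X$ is simply connected, $f$ lifts to a map $\tilde f:X\to\tilde Y$. Put $y=\tilde f(U)$. Let $G$ be the group of pairs consisting of an element of $G_1$ and a lift of its action to $\tilde Y$. Then (a) holds, and $G\to G_1$ is onto with countable kernel.

The stabiliser $N$ of $y$ maps isomorphically onto the normaliser $N_{G_1}(W)$. Use this isomorphism to topologise $N$ and to regard $W$ as a subgroup of $N$. The pointwise stabiliser of any finite edge path starting at $y$ is open in $N$. So $G$ has a σ-compact tdlc topology in which $N$ is open, and $G\to G_1$ is continuous. This gives (b).

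For $h\in H$, let $\tilde h$ be its lift that sends $y$ to $\tilde f(hUh^{-1})$. By (5.3) and the connectedness of $X$, we have $\tilde h\tilde f(V)=\tilde f(hVh^{-1})$ for every vertex $V$. Hence $h\mapsto\tilde h$ is a homomorphism. On $U$ it is the inclusion in $N$, so it is continuous. It lifts the embedding $H\to G_1$, so it is an embedding.

An edge $e$ from $y$ to $ty$ lies over an edge $W\to W'$ with $W'\lhd W$. Thus $W$ fixes $e$, and in particular $W\le tNt^{-1}$. The subgroups $W'$ and $tWt^{-1}$ of $tNt^{-1}$ have the same image in $G_1$, so they are equal. This proves (c).

Finally, every $\overline{D_V}$ with $V$ a vertex of $X$ is conjugate to $W$ in $G_1$, and $H\cap\overline{D_V}=V$. These groups $V$ intersect in $K$, which proves (d). ∎

## 6. Making stabilisers compactly generated

Galvin [Ga] proved that every countable subset of the full symmetric group on an infinite set lies in a $2$-generator subgroup. We combine this with a version of the wreath product trick of [NN].

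**Lemma 6.1.** *Let $P$ be any group and $J$ a countably infinite set. Every countable subset of $P^J\rtimes\mathrm{Sym}(J)$ lies in a finitely generated subgroup.*

*Proof.* Split $J$ into two infinite sets. By Galvin's theorem, it suffices to show that any sequence $f_1,f_2,\dots\in P^J$ supported on one of them, say $J_0$, lies in a subgroup generated by one element and countably many permutations.

Identify $J$ with $J_0\times\mathbb Z^2$, with $J_0$ at the origin. Define $u\in(P^{J_0})^{\mathbb Z^2}$ by $u(n,k)=f_n$ for $n\ge1$ and $k\ge0$, and $u=1$ elsewhere. Let $\sigma_n$ shift the $n$th column up by one. Then $u(\sigma_nu\sigma_n^{-1})^{-1}$ is $f_n$ placed at $(n,0)$, which is conjugate to $f_n$ by a permutation. ∎

**Proposition 6.2.** *Let $G$ be a non-discrete σ-compact tdlc group. There are a tdlc group $G^*\ge G$ and a proper continuous retraction $G^*\to G$ with the following property, where stars denote preimages. If $B\le A$ are compact open normal subgroups of an open subgroup $M\le G$, then $M^*$ is an open subgroup of a compactly generated tdlc group $M^+$ in which $A^*$ and $B^*$ are normal.*

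*Proof.* Apply Construction 4.2, now taking $\pi$ to be the **inclusion** into $G$ on each profinite $C_i$. Put $G^*=\hat D$. Given $A$, $B$ and $M$, let $E=D_A$ and let $\chi:E\to A/B$ be the natural map. Let $\mathrm{Aut}(E,\chi)$ be the group of topological automorphisms $\alpha$ of $E$ with $\chi\alpha=\chi$.

**A decomposition of $E$.** Choose disjoint subsets $I_1,I_2,\dots$ of $I$, each consisting of $\kappa$ copies of $\mathbb Z$ and $\kappa$ copies of every open subgroup of $A$. Leave $\kappa$ copies of each of these groups unused. Put $Z_n=\mathop{\ast}_{i\in I_n}C_i\le E$. By the Kurosh theorem,
$$D_M=L*Z_1*Z_2*\cdots,$$
where $L$ contains $M$ and the unused copies, and every piece of $D_M$ is conjugate in $D_M$ into one of these factors.

Put $L_0=L\cap E$. Then $L/L_0\cong M/A$. Let $T\subset M$ be a transversal for this countable quotient. Since $E$ is normal in $D_M$ and contains every $Z_n$, we get
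$$E=L_0*(\mathop{\ast}_{j\in J}Z_j),\qquad J=T\times\mathbb N_{>0},\qquad Z_{(m,n)}=mZ_nm^{-1}.$$
Every piece of $E$ is conjugate in $E$ into one of these factors. So their Kurosh decompositions combine to give a marking of $E$ with its given pieces and topology.

The map $\pi$ sends each piece of $E$ isomorphically onto an open subgroup of $A$. Let $\mathcal F$ consist of the types $(V,V\to A/B)$ with $V$ open in $A$. By the choice of the $I_n$, the pair $(L_0,\chi)$ and all the pairs $(Z_j,\chi)$ are $\mathcal F$-saturated. By Lemma 4.1, they are all isomorphic.

**Two wreath products.** Consider the following subgroups of $\mathrm{Aut}(E,\chi)$.

- $\mathcal W_1$ consists of the automorphisms that permute the family formed by $L_0$ and the $Z_j$.
- $\mathcal W_2$ consists of the automorphisms that fix $L_0$ pointwise and permute the subgroups $L_0*Z_j$.

Continuity can be checked factor by factor, and $E$ is the amalgam of the groups $L_0*Z_j$ over $L_0$. Hence both subgroups are unrestricted wreath products of the form in Lemma 6.1.

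Let $M_0$ be the finite-index subgroup of $M$ that acts trivially on $A/B$. For $g\in M_0$, conjugation by $g$ is an element $\alpha\in\mathrm{Aut}(E,\chi)$ preserving $L_0$. For $m\in T$, write $gm=am'$ with $a\in A\le L_0$ and $m'\in T$. Then
$$\alpha(L_0*Z_{(m,n)})=L_0*Z_{(m',n)}.$$
Let $\beta$ agree with $\alpha$ on $L_0$ and be the identity on each $Z_j$. Then $\beta\in\mathcal W_1$ and $\alpha\beta^{-1}\in\mathcal W_2$. By Lemma 6.1, the automorphisms induced by any countable subset of $M_0$ lie in a finitely generated subgroup of $\mathrm{Aut}(E,\chi)$.

**The group $M^+$.** The centraliser of $E$ in $D$ is trivial, because $E$ contains two distinct free factors $C_i$. So conjugation identifies $D_M=EM$ with a subgroup of $\mathrm{Aut}(E)$. This subgroup is generated by $E$, countably many elements of $M_0$, and finitely many other elements of $M$.

It therefore lies in a group $D^+$ generated by $E$ and finitely many topological automorphisms preserving $\ker\chi=D_B$. Topologise $D^+$ by declaring $E$ open, and let $M^+$ be its completion. It is compactly generated and contains the completion $M^*$ of $D_M$ as an open subgroup. The subgroups $A^*=\overline E$ and $B^*=\overline{D_B}$ are normal in it. ∎

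## 7. Proof of Theorem A

It remains to prove (4)⇒(2). Enlarging $K$, we may assume that $H/K$ is second countable. Take $G$, $y$, $N$ and $W$ from Proposition 5.1, and $G^*$ from Proposition 6.2. The group $G^*$ acts on the same simply connected complex through $G$.

Choose representatives $e_1,\dots,e_k$ of the edge orbits, with $e_i$ running from $y$ to $t_iy$, where $t_i\in G$. Let $M_i=G_{e_i}$. Brown's theorem on actions on simply connected complexes [Br] gives a presentation
$$G^*=\langle N^*,t_1,\dots,t_k\mid t_i^{-1}mt_i=\theta_i(m)\ (m\in M_i^*),\ r_1,\dots,r_l\rangle.$$
Here $\theta_i(m)$ denotes the element $t_i^{-1}mt_i$ of $N^*$, and there is one relator $r_j$ for each orbit of $2$-cells.

By Proposition 5.1(c), the groups $t_iWt_i^{-1}\le W$ are compact open normal subgroups of $M_i$. Proposition 6.2 gives a compactly generated group $M_i^+\ge M_i^*$ in which $W^*$ and $t_iW^*t_i^{-1}$ are normal. Apply it also to $M_0=N$, with $A=B=W$, to obtain $M_0^+$.

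Let $G^+$ be obtained from $G^*$ by amalgamating with $M_i^+$ along $M_i^*$, for $0\le i\le k$. Inside $G^+$, put
$$N^+=\langle M_0^+,\ M_i^+,\ t_i^{-1}M_i^+t_i\ \ (1\le i\le k)\rangle.$$
This subgroup is open and compactly generated, and $W^*$ is normal in it. Extend $\theta_i$ to $M_i^+\to N^+$ by the same formula. Then
$$G^+=\langle N^+,t_1,\dots,t_k\mid t_i^{-1}mt_i=\theta_i(m)\ (m\in M_i^+),\ r_1,\dots,r_l\rangle.$$
Indeed, these relations hold in $G^+$ and imply its defining relations as an amalgam. They also express all of $N^+$ in terms of the $M_i^+$ and the $t_i$.

By Proposition 3.1, there is a profinite group $C$ such that $N^+\times C$ is open in a compactly presented tdlc group $P$. Form the tdlc group
$$G'=(G^+\times C)*_{N^+\times C}P.$$
It is presented by $P$ and the $t_i$, subject to $r_1,\dots,r_l$ and
$$t_i^{-1}(m,c)t_i=(\theta_i(m),c)\qquad((m,c)\in M_i^+\times C).$$
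It suffices to impose these last relations on a compact generating set of each $M_i^+\times C$. So $G'$ is compactly presented. The maps $H\to G\to G^*\to G'$ are embeddings. ∎

## 8. Simple groups

**Lemma 8.1.** *Every compactly presented tdlc group $G$ embeds in a compactly presented tdlc group generated by finitely many compact open subgroups.*

*Proof.* Let $U\le G$ be compact and open. The group $\Lambda=G/U[G,G]$ is finitely generated abelian. Let $m\ge1$ be the exponent of its torsion subgroup. Choose $s_1,\dots,s_r\in G$ mapping to a basis of a complement to the torsion subgroup, and let $\chi_i:G\to\mathbb Z$ be the corresponding coordinates. With $n=m+r+2$, embed $G$ in $G^n\rtimes\mathrm{Sym}(n)$ by
$$g\mapsto(\underbrace{g,\dots,g}_{m},\,s_1^{-m\chi_1(g)},\dots,s_r^{-m\chi_r(g)},1,1).$$
The coordinates of each such element sum to zero in $\Lambda$.

The subgroup of $G^n\rtimes\mathrm{Sym}(n)$ generated by all compact open subgroups contains $U^n$ and every involution. With $\tau=(1\,2)$, the element $(g,g^{-1},1,\dots,1)\tau$ is an involution. So this subgroup contains $(g,g^{-1})$ in any two coordinates. Taking commutators, it contains $([g,h],1,\dots,1)$. It therefore contains every tuple whose coordinates sum to zero in $\Lambda$. Since $G$ is compactly generated, its image lies in $\langle U_1,\dots,U_k\rangle$ for finitely many compact open subgroups $U_i$.

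Let $\tilde G$ be the amalgam of the $U_i$ over their common intersection. It is compactly presented, and the map $\tilde G\to\langle U_1,\dots,U_k\rangle$ is a local isomorphism with discrete kernel $R$. Choose a continuous set-theoretic lift $s:G\to\tilde G$.

Take a compact presentation of $G$ whose generating set $\Sigma$ is an identity neighbourhood. Evaluated through $s$, its relators lie in a compact subset of $R$, so they take finitely many values. Let $M$ be the quotient of $\tilde G$ by the normal closure of these values. It is compactly presented and generated by the $U_i$.

The map $s|_\Sigma$ extends to a continuous homomorphism $G\to M$. This homomorphism lifts the embedding above, so it is an embedding. ∎

*Proof of Theorem B, (3)⇒(2).* Apply Section 7 with $K=1$, and then Lemma 8.1. We obtain embeddings $H\le G\le M$, where $G$ is as in Proposition 5.1, and $M$ is compactly presented and generated by compact open subgroups $U_1,\dots,U_k$.

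Choose a compact open subgroup $U_0\le M$ with $U_0\cap G\le W$, and let $M$ act on $\Omega=\bigsqcup_{i=0}^kM/U_i$. The kernel is compact, and it meets $H$ trivially by Proposition 5.1(d). After dividing by it, $H$ embeds in a compactly presented closed subgroup $M\le\mathrm{Sym}(\Omega)$. This group has finitely many orbits and compact point stabilisers, and it is generated by its point stabilisers.

We now use Smith's construction, as in [BG]. Let $T$ be the $(|\Omega|,3)$-biregular tree. Colour its vertices so that the neighbours of each vertex of the first kind are coloured bijectively by $\Omega$, and those of each vertex of the second kind by $\{1,2,3\}$. Let $S=\mathcal U(M,\mathrm{Sym}(3))$ be the group of automorphisms preserving the two kinds whose local colour permutations lie in $M$ and $\mathrm{Sym}(3)$ respectively.

Both local groups are closed, have compact point stabilisers, and are generated by them. The group $\mathrm{Sym}(3)$ is transitive and not semiregular. Under these hypotheses, [Sm, Theorem 1] states that $S$ is closed in $\mathrm{Aut}(T)$, locally compact, non-discrete and abstractly simple.

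Fix a vertex $v$ of the first kind. Each $m\in M$ determines a unique automorphism that fixes $v$, applies $m$ to all colours in $\Omega$, and preserves the other colours. This is a continuous homomorphic section of the local action $S_v\to M$. Hence $M$, and so $H$, embeds in $S$.

Stabilisers of edges and of vertices of the second kind have finite orbits on $T$, so they are compact. In particular $S_v\to M$ has compact kernel, and $S_v$ is compactly presented. The group $S$ is transitive on vertices of the first kind, so it has finitely many orbits of edges. By Bass–Serre theory, $S$ is compactly presented. ∎

*Proof of Corollary C.* Part (a) follows from Theorem A, and (b) follows from Theorem B.

For (c), the automorphism group is second countable and has finite local type by Section 2. Embed it in a simple group by Theorem B. That group acts faithfully and properly on its Cayley–Abels graph.

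For (d), we use a theorem of Tucker-Drob [TD, Theorem 1.1]: for any countable family of vertex-transitive graphs, each of bounded degree, some finitely generated group coarsely embeds in none of them. By (b), every finitely generated group coarsely embeds in a Cayley–Abels graph of a compactly presented simple tdlc group. These graphs therefore form uncountably many quasi-isometry classes. ∎

## 9. Proof of Proposition D

Let $k=\mathbb R$ or $\mathbb Q_p$. Let $V$ be a discrete rational vector space with a symplectic form $\omega$ and a symplectic basis $x_n,y_n$ $(n\ge1)$. Give $V\times k$ the multiplication
$$(v,s)(v',s')=(v+v',s+s'+\omega(v,v')).$$
Put $H_k=(V\times k)\rtimes\mathbb Q_{>0}$, where the discrete group $\mathbb Q_{>0}$ acts by $\lambda(v,s)=(\lambda v,\lambda^2s)$. This is a second countable one-dimensional Lie group over $k$.

Every continuous finite-dimensional representation $\tau$ of $H_k$ is trivial on the subgroup $k$. Indeed, some $\tau(x_n)$ is a linear combination of $\tau(x_1),\dots,\tau(x_{n-1})$. It therefore commutes with $\tau(sy_n)$ for all $s\in\mathbb Q$. Hence $\tau(0,2s)=1$, and $\mathbb Q$ is dense in $k$.

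Suppose that $H_k$ embeds in a compactly generated locally compact group $G$, which is a $p$-adic Lie group if $k=\mathbb Q_p$. In the real case, $H_k$ has no nontrivial compact subgroups. We may then divide by the largest compact normal subgroup of $G^\circ$, and so assume that $G^\circ$ is a Lie group.

In both cases, $G$ has a continuous adjoint representation on a finite-dimensional Lie algebra $\mathfrak g$. It is trivial on the subgroup $k$. So a nonzero tangent vector $\xi$ to that subgroup lies in the centre $\mathfrak z$ of $\mathfrak g$.

The action of $G$ on $\mathfrak z$ has open kernel. In the real case this is because it factors through the tdlc group $G/G^\circ$. In the $p$-adic case it is because its derivative vanishes. The image is therefore finitely generated, and its matrix entries lie in a finitely generated subring $R\subset k$.

For each prime $\ell$, some element of the image multiplies $\xi$ by $\ell^{-2}$. So $\ell^{-2}$ is integral over $R$, which forces $\ell$ to be invertible in $R$. This cannot hold for all $\ell$, because a nonzero finitely generated commutative ring has a finite field as a quotient. ∎
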